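\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}\newcommand{\oo}{\mathfrak o}\newcommand{\dd}{\mathfrak d}\newcommand{\kk}{\mathbf k}
\newcommand{\LL}{\mathcal L}\newcommand{\RR}{\mathcal R}\newcommand{\BB}{\mathcal B}\newcommand{\CC}{\mathcal C}\newcommand{\PP}{\mathcal P}
\newcommand{\hL}{\widehat\Lambda}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ver}{ver}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Frob}{Frob}
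\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}{\bf\Large Non-commutative $p$-adic $L$-functions for holomorphic forms on $\GSp_{2n}$}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct the non-commutative $p$-adic standard $L$-function of an ordinary vector-valued Siegel cusp form of any degree and level, over Galois $p$-extensions $F/\Q$. It is a single unit in a localized Iwasawa algebra whose determinants are the critical values of all Artin twists, as predicted by Coates--Fukaya--Kato--Sujatha--Venjakob and Fukaya--Kato. The Galois group and the ramification at $p$ are arbitrary. We assume that $p$ is large for the weight, that the residual representation is irreducible, that $\mu=0$ over $\Q$, and that Frobenius is regular at the tamely ramified primes not dividing the level. Nothing is assumed about periods or Hecke algebras over $F$.

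The proof applies the pullback formula over all subfields of $F$ at once. The new ingredient is a Galois-equivariant presentation of a deformation ring. Its determinant projects onto the base changes of the cusp form and preserves the non-abelian congruences between Eisenstein series.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Congruences between critical $L$-values}
Deligne's conjecture says that a critical $L$-value is algebraic once it is divided by a period, and the Bloch--Kato conjecture describes the prime factors of the quotient. A finer prediction concerns all the twists of one motive by Artin representations. According to \cite{CFKSV,FK}, their normalized critical values should be the determinants of one element of $K_1$ of a non-commutative Iwasawa algebra. This amounts to a large system of congruences between $L$-values over different number fields.

In this paper we prove such a statement for the standard $L$-function of a Siegel cusp form. Since this $L$-function depends only on the restriction from $\GSp_{2n}$ to $\Sp_{2n}$, we let $\pi$ be a cuspidal automorphic representation of $\Sp_{2n}(\A)$, $n\ge1$. We assume that $\pi_\infty$ is the holomorphic discrete series of weight $\kk=(k_1\ge\dots\ge k_n)$ with $k_n>n$. Fix an integer $1\le r\le k_n-n$ and a Dirichlet character $\chi_0$ with $\chi_0(-1)=(-1)^{r+n}$, so that $1-r$ is critical for $L(s,\pi\times\chi_0)$. Let $N$ be an even multiple of the conductor of $\chi_0$ such that $\pi$ has a vector of principal level $N$.

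Fix a prime $p\nmid N$ and an isomorphism $\C\cong\overline\Q_p$, with valuation $\val(p)=1$. Let $\rho_\pi$ be the $(2n+1)$-dimensional $p$-adic Galois representation of $\pi$. We assume:
\begin{itemize}
\item[(a)] $p>2k_1$, the prime $p$ is unramified in the field generated by $\chi_0$ and the Hecke eigenvalues of $\pi$, and $\bar\rho_\pi$ is absolutely irreducible.
\item[(b)] $\pi$ is ordinary at $p$. That is, the normalized Jacquet module of $\pi_p$ for the Borel subgroup has an exponent $\theta=(\theta_1,\dots,\theta_n)$ with $\val\theta_i(p)=i-k_i$.
\end{itemize}
For a finite set $S$ of primes containing those dividing $Np$, and an Artin representation $\tau$ unramified outside $S$ whose image is a $p$-group, put
\begin{equation}\label{Lstar}
L^*_S(\tau)=\Omega^{-\dim\tau}\Big[L^S(s,\pi\times\tau\chi_0)\prod_{i=1}^n\gamma(s,\theta_i\chi_{0,p}\otimes\tau_p,\bar\psi_p)^{-1}\Big]_{s=1-r}.
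\end{equation}
Here $L^S$ is the Euler product over the finite primes outside $S$, and $\psi$ is the standard additive character. The $\gamma$-factors give the usual modified Euler factor at $p$.

The period $\Omega$ depends neither on $\tau$ nor on $S$, and is defined in Sect.~\ref{s:period}. It is an archimedean constant times the Petersson norm of a primitive ordinary form, divided by the size of an adjoint Selmer group $\Sel$. It is thus the analogue of Hida's canonical period, with the congruence number replaced by its Galois-theoretic counterpart.

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$. Let $\OO$ be the ring of integers of a large enough finite unramified extension of $\Q_p$, and put $\Lambda=\OO[[\Gamma]]$. If $\Sel$ is finite and $S$ consists of the primes dividing $Np$, then the numbers $L^*_S(\nu)$, for $\nu$ a finite order character of $\Gamma$, are the values of an element $\LL_\pi\in\Lambda$. Our last hypothesis is that its $\mu$-invariant vanishes.
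\begin{itemize}
\item[(c)] $\Sel$ is finite and $\LL_\pi\notin p\Lambda$.
\end{itemize}

\begin{theorem}\label{main}
Assume {\rm(a), (b), (c)}. Let $\Sigma$ be a finite set of primes $q\equiv1\pmod p$, $q\nmid N$, such that $\bar\rho_\pi(\Frob_q)$ has distinct eigenvalues. Let $S$ consist of $\Sigma$ and the primes dividing $Np$. Let $F/\Q$ be any finite Galois $p$-extension unramified outside $S$, with group $G$. Then there is a unit
$$\LL\in\Lambda_{(p)}[G]^\times$$
such that, for every representation $\tau$ of $G$, the determinant $\det\tau(\LL)$ lies in $\Lambda\otimes_\OO\overline\Z_p$ and
$$\nu\big(\det\tau(\LL)\big)=L^*_S(\tau\otimes\nu)\qquad\text{for all finite order characters $\nu$ of $\Gamma$.}$$
If $L^*_S(1)$ is a $p$-adic unit, then $\LL$ can be chosen in $\Lambda[G]^\times$.
\end{theorem}

When $F\cap\Q_\infty=\Q$, the ring $\Lambda_{(p)}[G]$ is the localization of $\OO[[\Gal(F\Q_\infty/\Q)]]$ at the canonical Ore set of \cite{CFKSV}. The class of $\LL$ in $K_1$ is then a non-commutative $p$-adic $L$-function in the sense of that paper, for the period $\Omega$. Here are two consequences that do not mention $K$-theory.

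\begin{corollary}\label{cor}
Keep the hypotheses of Theorem \ref{main}, and let $\mathcal G$ be the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S$.
\begin{enumerate}
\item If two Artin representations $\tau,\tau':\mathcal G\to\GL_d(\overline\Z_p)$ are congruent modulo $a\in\overline\Z_p$, then $L^*_S(\tau)\equiv L^*_S(\tau')\pmod a$.
\item If $L^*_S(1)$ is a unit, there is $\LL\in\OO[[\mathcal G]]^\times$ with $\det\tau(\LL)=L^*_S(\tau)$ for every Artin representation $\tau$ of $\mathcal G$.
\end{enumerate}
\end{corollary}

We add some comments on the hypotheses.

\begin{remark}
Condition (c) involves $\Q$ only. In Appendix \ref{app} we show, for regular weights and a non-zero interior critical value, that it holds for all but finitely many primes satisfying (a), (b) and $\Sel=0$.
\end{remark}

\begin{remark}
The lowest weight $\kk=(n+1,\dots,n+1)$ is allowed. By \cite{NT,Art}, the $2n$-th symmetric power of a non-CM elliptic curve over $\Q$ comes from such a $\pi$, and (a), (b) then hold for all large ordinary primes.
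\end{remark}

\begin{remark}
Suppose that $\bar\rho_\pi(G_{\Q(\mu_p)})$ has no quotient of order $p$ and contains an element with distinct eigenvalues. Then every finite $p$-group occurs as $G$ for some $\Sigma$. Indeed, the Scholz--Reichardt construction \cite[\S2.1]{Ser} selects its ramified primes by Chebotarev conditions in $p$-extensions of $\Q(\mu_p)$.
\end{remark}

\begin{remark}
The condition on $\Frob_q$ is used only in Lemma \ref{length}. We have not been able to remove it; with our method this seems to require a form of Ihara's lemma. Also, we prove the existence of $\LL$, and not the main conjecture that relates it to a Selmer complex.
\end{remark}

\subsection{Earlier work}
The pullback formula of Garrett, B\"ocherer and Piatetski-Shapiro--Rallis is the main source of arithmetic information on standard $L$-functions. Pitale, Saha and Schmidt \cite{PSS} made it explicit for vector-valued forms of arbitrary level and suggested using it towards the Bloch--Kato conjecture. We use their basic identity and their sections at the bad primes. Commutative $p$-adic standard $L$-functions are due to B\"ocherer--Schmidt \cite{BS}, Liu \cite{Liu1} and Liu--Rosso \cite{LR}. Our sections at $p$ and $\infty$ are variants of theirs and of those in \cite{EHLS}.

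For the Tate motive over totally real fields, which is formally the case $n=0$, the non-commutative $p$-adic $L$-function was constructed under a $\mu=0$ hypothesis by Ritter--Weiss \cite{RW1} and Kakde \cite{Kak}. The strategy, due to Burns and Kato, is to prove congruences between the abelian $p$-adic $L$-functions of the subfields. There are also results for CM elliptic curves \cite{BV}. For other motives the literature contains some of the required congruences. Delbourgo--Ward \cite{DW} proved a weak form of Kato's congruences for elliptic curves. The work closest to ours is that of Bouganis \cite{Bou}, who studied the congruences for extensions of degree $p$ by the doubling method on definite unitary groups, with explicit results in one and two variables. We know of no published construction of the $K_1$-element for Siegel modular forms of any degree $n\ge1$ and general $p$-groups.

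\subsection{The projection to $\pi$ and Tate's determinant}
The Fourier coefficients of a Siegel Eisenstein series over $F$ are essentially weighted counts of $G$-sets. Those over the subfield $F^H$ are the same counts taken over the $H$-fixed points. Families of this shape, which we call \emph{coherent}, satisfy all the congruences one needs.

The difficulty is the projection to the base change of $\pi$. Over each field this introduces a congruence denominator, which grows with the field. If the denominators are cleared wastefully, every term becomes divisible by $p$ and the congruences say nothing.

We show that the ordinary deformation ring of $\bar\rho_\pi$ over $F$ has a presentation whose generators and relations are permuted \emph{freely} by $G$, in equal numbers. Tate's determinant \cite[Appendix]{MR} then gives, over each $F^H$, a Hecke operator $t_H$ that is a multiple of the projection. Expanding the determinant shows that $(t_H)$ is itself coherent. Over $\Q$ the multiple is controlled by $\Sel$, so the projected Eisenstein series is non-zero modulo $p$ by (c). Coherence carries this non-vanishing up to $F$, in the manner of Smith theory (compare \cite{TV}). No $R=T$ theorem and no multiplicity one statement is needed.

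The periods over the subfields remain unknown constants. They are eliminated by the $K_1$ criterion of Sect.~\ref{s:K1}, a version of the argument of Ritter and Weiss that tolerates such constants.

\section{Preliminaries}
\subsection{Notation and modular forms}\label{s:forms}
The field $F$ is totally real, since $p$ is odd. We write $F_H=F^H$. The letter $K$ denotes a subfield of $F$, with ring of integers $\oo$ and different $\dd$. A subscript $\ell$ means $\otimes\Z_\ell$. We normalize $\psi_\infty(x)=e^{2\pi ix}$ and compose $\psi$ with the trace when working over $K$. Reciprocity maps send uniformizers to arithmetic Frobenius elements, and $\epsilon$ is the cyclotomic character. Let $E$ be the fraction field of $\OO$. We assume that $\OO$ contains the roots of unity of order $N\prod_{q\in\Sigma}q$. Put $k=r+n$.

In a symplectic group we write $m(a)=\diag(a,{}^ta^{-1})$, $n(x)=\mat1x01$ and $\bar n(x)=\mat10x1$. The upper and lower unipotent subgroups of $\GL_n$ are $N^+$ and $N^-$. For a compact group $C$, $e_C$ is the averaging operator.

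A \emph{modular form over $K$} is a holomorphic Hilbert--Siegel form of degree $n$ and weight $\kk$ at each real place. We record only its highest weight coordinate, which determines it because congruence subgroups are Zariski dense. Let $f$ be spherical outside $S$, and let $y\in\GL_n(\A_{K,f})$ be trivial at $S$. The $T$-th Fourier coefficient of $m(y)f$ depends only on the lattice $L=y\oo^n$, and we call it $a(T,L;f)$. As $F/\Q$ is unramified outside $S$, the pairs $(T,L)$ over $F_H$ are the $H$-fixed pairs over $F$.

By the normal basis theorem, the principal units of $F_p$ contain an open free $\Z_p[G]$-module, with a generator $u_0$. Let $J$ be its product with the roots of unity of $F_p$ of order prime to $p$, and put $J_K=J\cap K_p$. Let $\BB\subset\Sp_{2n}(K_p)$ be generated by $n(\dd^{-1}\Sym_n(\oo_p))$, $m(N^+(\oo_p))$ and $m(\diag(J_K,\dots,J_K))$.

For $t=\diag(t_i)$ write $t^{\kk-c}=\prod t_i^{k_i-c}$. Fix $t=\diag(p^{nh},\dots,p^{2h},p^h)$, with $h\ge1$ as in Sect.~\ref{s:sections}. On $\BB$-fixed forms define
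$$Uf=(t^{\kk-n-1})^{[K:\Q]}\sum_{g\in\BB m(t)\BB/\BB}gf .$$
Let $e$ be the projection to the generalized eigenspaces of $U$ with unit eigenvalue. The part of an admissible representation on which $U$ is invertible injects into the Jacquet module for the Borel subgroup. Moreover $U$ lowers the level at $p$, so the image of $e$ in a fixed tame level is finite-dimensional.

\subsection{Galois representations}\label{s:galois}
We use the following consequences of Arthur's classification \cite{Art} (completed in \cite{AGIKMS,HD}) and of \cite{BLGGT}. Let $\pi'$ be cuspidal over $K$ and holomorphic of weight $\kk$. There is a semisimple self-dual $\rho_{\pi'}:G_K\to\GL_{2n+1}(\overline\Q_p)$ of determinant $1$ whose Frobenius eigenvalues are the Satake parameters of $\pi'$. Suppose that it is irreducible. Then it is orthogonal and de Rham, with Hodge--Tate weights $0,\pm(k_i-i)$. Since the local correspondence respects cuspidal support \cite{Xu}, we also have:
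\begin{itemize}
\item[(LG)] If $v$ is a finite place, possibly above $p$, and $\theta'$ is an exponent of the normalized Jacquet module of $\pi'_v$ for the Borel subgroup, then the semisimplified Weil--Deligne representation of $\rho_{\pi'}$ at $v$ is $1\oplus\bigoplus_i(\theta_i'\oplus\theta_i'^{-1})$.
\end{itemize}
A system of Hecke eigenvalues occurring in modular forms modulo cusp forms comes, through the Siegel operator, from a cusp form of smaller degree. It therefore has a reducible Galois representation.

Suppose that $\rho_{\pi'}$ is irreducible and $e\pi'\ne0$, with exponents $\theta'_{i,v}$ for $v\mid p$. Weak admissibility gives $\sum_{i\le j}\val\theta'_{i,v}(p)\ge[K_v:\Q_p]\sum_{i\le j}(i-k_i)$ for all $j$. The valuation of the eigenvalue of $U$ is a combination of the differences with positive coefficients, so all these are equalities. Hence $\rho_{\pi'}|_{G_{K_v}}$ preserves a complete self-dual flag (compare \cite[Thm.~2.4]{Tho}). Its first $n$ graded characters $\delta_{i,v}$ satisfy
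\begin{equation}\label{ord}
\textstyle\prod_{v\mid p}\delta_{i,v}=\epsilon^{k_i-i}\quad\text{on }J_K .
\end{equation}
If moreover $\rho_{\pi'}=\rho_\pi|_{G_K}$, then (LG) and the valuations force $\theta'_{i,v}=\theta_i\circ N_{K_v/\Q_p}$.

We realize $\rho_\pi$ in the split group $\SO_{2n+1}(\OO)$. Complex conjugation has trace $\pm1$ by \cite{Tay}. Since $p>2n+1$ and $G$ is a $p$-group, Clifford theory shows that $\bar\rho_\pi|_{G_F}$ is absolutely irreducible. Since $p>2k_1$, the $2n+1$ graded characters of $\bar\rho_\pi$ are distinct on the inertia group at each place of $F$ above $p$.

Let $\mathfrak g$ be the adjoint representation of $\rho_\pi$ on $\mathfrak{so}_{2n+1}(\OO)$. Let $\mathfrak b$ be the stabilizer of the flag at $p$, and $\mathfrak t$ its toral quotient. We define $\Sel$ to be the group of classes in $H^1(\Q,\mathfrak g\otimes E/\OO)$ that are unramified outside $Np$ and that come, at $p$, from a class in $H^1(\Q_p,\mathfrak b\otimes E/\OO)$ with unramified image in $H^1(\Q_p,\mathfrak t\otimes E/\OO)$. Put $\eta=p^{\operatorname{length}_\OO\Sel}$.

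\section{Coherent families and $K_1$}\label{s:K1}
\subsection{Coherent systems}
Let a finite $p$-group $Q$ act on a commutative ring $D$. A system $(x_H)_{H\le Q}$ of elements of $D$ is \emph{coherent} if there are a finite $Q$-set $Y$ and an equivariant map $w:Y\to D$ with
$$x_H=\sum_{y\in Y^H}w(y)\qquad\text{for all }H.$$
These systems form a Burnside ring with coefficients; compare \cite{DS}.

\begin{lemma}\label{coh}
\begin{enumerate}
\item Coherent systems form a ring.
\item Let $Y$ be a finite $Q$-set. For $y\in Y$ let $x(y)$ be a coherent system for the stabilizer of $y$, with $x(gy)_{gHg^{-1}}=g\,x(y)_H$. Then $\big(\sum_{y\in Y^H}x(y)_H\big)_H$ is coherent.
\item A system with $x_{gHg^{-1}}=gx_H$ is coherent if and only if, for all $H$,
$$\sum_{H\le H'\le N(H)}\mu(H,H')\,x_{H'}\in\Tr_{N(H)/H}(D^H),$$
where $\mu$ is the M\"obius function of the lattice of subgroups.
\end{enumerate}
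\end{lemma}
\begin{proof}
For 1 and 2, take disjoint unions, products and induced sets. In a $p$-group $\mu(H,H')=0$ unless $H$ is normal in $H'$. So by M\"obius inversion the sum in 3 is the sum of $w(y)$ over the $y$ with stabilizer exactly $H$, which is a trace. Conversely, if it is the trace of $b_H$, take one orbit $Q/H$ for each conjugacy class, with $w(gH)=gb_H$.
\end{proof}

Let $\hL$ be the $p$-adic completion of $\Lambda_{(p)}$. Let $\kappa:\Gamma\to1+p\Z_p$ be the cyclotomic character, and put $\tilde\gamma=\kappa(\gamma)^r\gamma$. Let $\varphi$ be the continuous endomorphism of $\Lambda$ and $\hL$ that is the Frobenius on $\OO$ and has $\varphi(\tilde\gamma)=\tilde\gamma^p$. For a group $H$ of order $p^j$ put $\varphi_H=\varphi^j$.

\begin{lemma}\label{norm}
Let $B$ be $\Lambda$ or $\hL$, with trivial action of $Q$. For $b\in B$ the system $(\varphi_H(b)^{[Q:H]})_H$ is coherent.
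\end{lemma}
\begin{proof}
Consider the set of $b$ for which this holds for all $Q$. It contains the roots of unity in $\OO$ and the elements $\tilde\gamma$, whose systems are constant. It is closed under products. It is closed under sums by Lemma \ref{coh}, since
$$\varphi_H(a+b)^{[Q:H]}=\sum_{Y\subset Q,\ HY=Y}\varphi_H(a)^{|Y|/|H|}\varphi_H(b)^{|Q\setminus Y|/|H|}.$$
The coherent systems form a finite $B$-algebra, so the set is also closed under limits and under inversion of units. Hence it is all of $B$.
\end{proof}

Now let $A\trianglelefteq C\le G$, and let $Q=C/A$ act on $B[A^\ab]$ by conjugation. For $A\le H\le C$ let
$$\ver_H:B[H^\ab]\to B[A^\ab]$$
be the ring homomorphism given by the transfer on $H^\ab$ and by $\varphi_{H/A}$ on $B$. We call a family $x_H\in B[H^\ab]$, $H\le G$, \emph{coherent} if $(\ver_Hx_H)_{A\le H\le C}$ is a coherent system for every such pair $A,C$. As in the last proof, coherence passes to limits and to inverses.

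We need two kinds of determinants. For $u\in B[G]$ let $\det_H(u)\in B[H^\ab]$ be the determinant of $u$ on $B[G]\otimes_{B[H]}B[H^\ab]$, so that $\chi(\det_Hu)=\det(\Ind_H^G\chi)(u)$.

Next, let $P=\OO[X_z]$ be a polynomial ring whose variables are permuted freely by $Q$, and let $P_H$ be the quotient by all $X_{gz}-X_z$, $g\in H$. Define $\ver_H:P_H\to P$ by $X_z\mapsto\prod_{g\in H}X_{gz}$ and by $\varphi_H$ on $\OO$. An \emph{equivariant matrix} is a matrix $a=(a_{ij})$ over $P$, indexed by a finite free $Q$-set $I$, with $a_{gi,gj}=ga_{ij}$. We write $a^H$ for the matrix $(\sum_{g\in H}a_{i,gj})_{i,j\in H\backslash I}$ over $P_H$.

\begin{lemma}\label{det}
The family $(\det_Hu)_H$ is coherent. So is the system $(\ver_H\det a^H)_H$ with values in $P$.
\end{lemma}
\begin{proof}
Both are determinants of weighted directed graphs on which $Q$ acts freely. In the first case the vertices are the cosets $x\in G/A$, with an edge from $x$ to $gx$ of scalar weight $u_g$ for each $g\in G$. In the second, the vertices are $I$, with one edge for each monomial in $a_{ij}$, whose scalar weight is the coefficient.

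The determinant at level $H$ is a sum over the ways to cover the vertices of the quotient graph by disjoint cycles. These correspond to the $H$-stable cycle covers $Y$ of the graph itself. A cycle of length $l$ lifts to an odd number of cycles of length an odd multiple of $l$, so the signs agree. The term of $Y$ is the product of its sign, its scalar weights, and an element of $H^\ab$ or a monomial. Under $\ver_H$ this last factor becomes the corresponding factor $m(Y)$ for the full graph. For monomials this is clear, and for $H^\ab$ it is the formula for the transfer in terms of cycles.

Thus, if $Y$ has stabilizer $Q_Y$ and $b$ is the product of the scalar weights over $Q_Y\backslash Y$, its term at $H\le Q_Y$ becomes $\operatorname{sgn}(Y)\,m(Y)\,\varphi_H(b)^{[Q_Y:H]}$. Now apply Lemmas \ref{norm} and \ref{coh}.
\end{proof}

\subsection{A criterion for being a determinant}
\begin{proposition}\label{K1}
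Let $B$ be $\Lambda$ or $\hL$, and let $v_H\in B[H^\ab]^\times$ be a coherent family of units. Let $l$ be a homomorphism from the group of virtual characters of $G$ to $(\hL\otimes_\OO\overline\Q_p)^\times$. Suppose that there are constants $c_H\in\overline\Q_p^\times$, with $c_G\in\OO^\times$, such that
$$\chi(v_H)=c_H\,l(\Ind_H^G\chi)\qquad\text{for all $H$ and all characters $\chi$ of $H^\ab$.}$$
Then there is $u\in B[G]^\times$ with $l(\tau)=\det\tau(u)$ for all $\tau$.
\end{proposition}
\begin{proof}
If $G$ is abelian, take $u=v_G/c_G$. Otherwise choose a central element $z$ of order $p$ that is a commutator. Every irreducible representation of $G$ is induced from a character of a subgroup containing $z$, and we consider only such subgroups.

By Lemma \ref{det} we may divide $l$ and $(v_H)$ by the determinants of any unit of $B[G]$. By induction, applied to $G/\langle z\rangle$, we may thus assume that $l$ is trivial on the representations of $G/\langle z\rangle$. Then $v_H\equiv c_H$ modulo $z-1$. So $c_H$ is the augmentation of $v_H$, and the $c_H$ form a coherent family of units. Hence
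$$x_H=v_H/c_H\in1+(z-1)B[H^\ab]$$
is a coherent family, with $\chi(x_H)=l(\Ind\chi)$.

We have $(z-1)^p\in p(z-1)\Z_p[z]$. So $\log x_H$ converges in $B[H^\ab]$, and $(z-1)^j/j!\in(z-1)\Z_p[z]$ for $j\ge1$. Let $y=\sum y_g[g]$ be the combination of conjugacy classes, with coefficients in $\hL\otimes\overline\Q_p$, such that $\tr\tau(y)=\log l(\tau)$ for all $\tau$.

We claim that $y_g\in B$. Take $A=\langle g,z\rangle$ and let $C$ be the centralizer of $g$, so that $A$ is central in $C$. By the formula for induced characters, the coefficient of $g$ in $\log x_A$ is $[C:A]y_g$. For $A<H\le C$ the transfer sends $z$ to $z^{[H:A]}=1$, so $\ver_Hx_H=1$. Part 3 of Lemma \ref{coh} now gives $x_A\equiv1\pmod{[C:A]}$. Hence $\log x_A\equiv0\pmod{[C:A]}$, which proves the claim.

The image of $y$ for $G/\langle z\rangle$ is zero, so $y$ is the class of $(z-1)a$ for some $a\in B[G]$. As $z$ is a commutator, some $g_0$ is conjugate to $zg_0$, and the class of $(z-1)g_0$ is zero. Subtracting a multiple of $g_0$, we may assume that $a$ is in the augmentation ideal, so that $a^j\to0$ $p$-adically. Then $\exp((z-1)a)$ converges in $1+(z-1)B[G]$, and the logarithm of its determinant at $\tau$ is $\tr\tau(y)$. Dividing by it, we may assume that all $\chi(x_H)$ are $p$-power roots of unity.

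We show that $x_H=1$ by descending induction on $H$. We have $x_G=1$ because $z\in[G,G]$. Otherwise $H$ has index $p$ in a subgroup $C$ with $x_C=1$, and $x_H-1$ is a trace for $C/H$. So the coefficient of the identity in $x_H$ is $\equiv1\pmod p$. This coefficient is the average of the $\chi(x_H)$. It lies in $B\cap\Z[1/p,\mu_{p^\infty}]=\Z$ and has absolute value at most $1$. So it equals $1$, and every $\chi(x_H)$ is $1$. Thus $l=1$.
\end{proof}

\section{Eisenstein series and zeta integrals}
In this section $K=F_H$. The letter $\chi$ denotes the product of $\chi_0$, a character of $H^\ab$ and a finite order character of $\Gamma$, viewed as a Hecke character of $K$. It has sign $(-1)^k$ at each real place.

\subsection{The choice of sections}\label{s:sections}
Write symmetric matrices of size $2n$ as $\beta=\mat{T}{R/2}{{}^tR/2}{T'}$. Let $\Delta_j$ be the $j$-th leading principal minor, and put $\Delta(R)=\prod_{j=1}^n\Delta_j(R)^{k_j-k_{j+1}}$, where $k_{n+1}=k$.

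Regard $\beta$ as the Gram matrix of $X,Y\in M_{2k,n}$. Project $\Delta(R)$ to the polynomials pluriharmonic in $X$, along the ideal generated by the entries of $T={}^tXX$. The result is invariant under ${\rm O}(2k)$, so it is a polynomial $\PP(\beta)$ with rational coefficients. It is congruent to $\Delta(R)$ modulo the entries of $T$. It is also pluriharmonic in $Y$, because a Laplacian in $Y$ takes it to an invariant of larger degree in $X$ than in $Y$, which lies in that ideal and is pluriharmonic in $X$. For $g$ upper triangular with diagonal $t'$,
\begin{equation}\label{semi}
\PP(\beta[g\oplus1])=t'^{\,\kk-k}\,\PP(\beta).
\end{equation}
By \cite{Ibu}, the differential operator attached to $\PP$, followed by restriction to the diagonal, takes forms of degree $2n$ and weight $k$ to forms of weight $\kk$ in each of two variables. Choose $h\ge1$ such that $p^h\PP$ has $p$-integral coefficients.

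We use sections on $\Sp_{4n}(\A_K)$ with $f(m(a)n(x)g)=\chi(\det a)|\det a|^{s+n}f(g)$. At real places take the normalized vector of weight $k$, and at finite places outside $S$ the normalized spherical vector. Above $\ell\in S$ take the section supported on the big cell for which $X\mapsto f(wn(X))$, $w=\mat0{-1}10$, has the following Fourier transform $\Phi_\ell$ with respect to $\bar\psi(\tr\beta X)$.
\begin{itemize}
\item For $\ell\ne p$, let $\ell^c$ be the exact power of $\ell$ in $N\prod_{q\in\Sigma}q$. Then $\Phi_\ell(\beta)=\bar\psi_\ell(\tr R)$ if $\ell^c\beta$ is half-integral over $\oo_\ell$, and $\Phi_\ell(\beta)=0$ otherwise.
\item Let $\CC=N^-(\oo_p)\diag(J_K,\dots,J_K)N^+(\oo_p)$. Then $\Phi_p(\beta)=\chi_p(\det R)$ if $T\in p^h\Sym_n(\oo_p)$, $T'\in\Sym_n(\oo_p)$ and $R\in\CC$, and $\Phi_p(\beta)=0$ otherwise.
\end{itemize}
For $\ell\ne p$ put $\mathfrak a=\ell^c\dd^{-1}\oo_\ell$. The ramification at $\ell$ is tame, so $\mathfrak a$ is divisible by every prime above $\ell$, and $\chi_\ell$ is trivial on $1+\mathfrak a$. Our section is, up to a constant, that of \cite[\S4.2]{PSS} for the principal congruence subgroup $\Gamma(\mathfrak a)$.

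\subsection{The Fourier expansion}
Multiply the Eisenstein series of this section by $L^S(s+n,\chi)\prod_{i=1}^nL^S(2s+2n-2i,\chi^2)$. Let $\chi_\beta$ be the quadratic character of $K(\sqrt{(-1)^n\det\beta})$.

\begin{proposition}\label{fourier}
The resulting series is regular at $s=1-r$, and its value there is a holomorphic form $E_\chi$ of weight $k$. After division by a non-zero constant independent of $\chi$ and $S$, the Fourier coefficient of $m(y)E_\chi$ at $\beta$, for $y$ trivial at $S$, is zero unless $\beta$ is totally positive, and is then
\begin{equation}\label{coef}
\chi(\det y)^{-1}|\det y|^k\,L^S(1-r,\chi\chi_\beta)\prod_{v\nmid S}F_v\big(\beta[y_v],\chi(\varpi_v)q_v^{k-2n-1}\big)\prod_{\ell\in S}\Phi_\ell(\beta).
\end{equation}
\end{proposition}
Here $F_v$ is the polynomial part of the Siegel series. By Kitaoka's formula \cite{Kit} (see also \cite{CY}), for a quadratic lattice $M$ of rank $2n$ at an odd place with residue field of size $q$,
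\begin{equation}\label{siegel}
F_v(M,X)=\sum_{M\subset M'\subset M'^\vee}(q^{2n+1}X^2)^{\operatorname{length}(M'/M)}\,G_v(M',X).
\end{equation}
Let $d$ be the rank of the reduction of the form on $M'$. Then $G_v=1$ if $d=2n$, and otherwise
$$G_v(M',X)=(1-\xi q^nX)(1+\xi'q^{2n-d/2}X)\prod_{n<i<2n-d/2}(1-q^{2i}X^2).$$
In this formula $\xi=\chi_\beta(\varpi_v)$, or $0$ if $\chi_\beta$ is ramified at $v$. Also $\xi'=0$ for odd $d$, while for even $d$ we have $\xi'=\pm1$ according as the non-degenerate part of the reduction is split or not.

\begin{proof}[Proof of Proposition \ref{fourier}]
By weak approximation it suffices to consider arguments that are trivial at $S$. There only the big cell contributes, so each Fourier coefficient is a product of local Whittaker integrals. The function $\Phi_p$ is supported on matrices invertible modulo $p$, so only non-singular $\beta$ occur. The places outside $S$ give $L^S(s,\chi\chi_\beta)\prod F_v(\beta[y_v],\chi(\varpi_v)q_v^{-s-n})$, times $\chi(\det y)^{-1}|\det y|^{n+1-s}$.

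At a real place the integral is Shimura's confluent hypergeometric function, which is entire in $s$ \cite[(4.34.K) and Thm.~4.2]{Shi}. At $s=1-r$ its parameters are $(n+\frac12,\,n+\frac12-k)$. If $\beta>0$ it gives a non-zero constant times $e^{2\pi i\tr\beta Z}$. If $\beta$ has $j$ negative eigenvalues it contains the factor $\prod_{i<j}\Gamma(n+\frac12-k-\frac i2)^{-1}$, which vanishes for $j\ge2$. If $j=1$, then $\chi\chi_\beta$ has sign $(-1)^{r+1}$ at that place, and $L^S(1-r,\chi\chi_\beta)=0$. (For $r=1$ and the trivial character, this uses $S\ne\emptyset$.)
\end{proof}

Let $D_\chi$ be the form in two variables obtained by applying the operator of $\PP$ to $E_\chi$ at every real place. Its coefficient at $(T,L)$ in the first variable and $T'$ in the second is the finite sum over $R$ of \eqref{coef} times $N_{K/\Q}\PP(\beta)$. In the first variable $D_\chi$ is fixed by $\BB$ and by the groups $\Gamma(\mathfrak a)$. \emph{All operators will act in the first variable}, unless we say otherwise.

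\begin{lemma}\label{Up}
For $j\ge1$, the Fourier coefficients of $U^jD_\chi$ are given by the same sum, with $\Phi_p(\beta)N_{K/\Q}\PP(\beta)$ replaced by
$$\chi_p(\det R)\,N_{K/\Q}\big((t^j)^{\kk-k}\PP(\beta)\big)$$
if $T,T'\in\Sym_n(\oo_p)$ and $R\in N^-(\oo_p)\,t^{-j}\diag(J_K,\dots,J_K)N^+(\oo_p)$, and by $0$ otherwise. On this set $(t^j)^{\kk-k}\PP(\beta)$ is $p$-integral.
\end{lemma}
\begin{proof}
The cosets in $U^j$ are represented by the elements $n(x)m(g)$, with $g=ut^j$ and $u\in N^+(\oo_p)/t^jN^+(\oo_p)t^{-j}$. Translation by $m(g)$ replaces $\Phi_p(\beta)$ by $\chi_p(\det g)^{-1}|\det g|_p^k\,\Phi_p(\beta[g\oplus1])$. The sum over $x$ multiplies this by $|\det g|_p^{-n-1}$ and imposes that $T$ be integral. Then $T[g]\in p^h\Sym_n(\oo_p)$ automatically. The sets ${}^tg^{-1}\CC$ are disjoint, and their union is the set in the statement. The last assertion follows from \eqref{semi} and the choice of $h$.
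\end{proof}

\subsection{The local integrals}
Let $e_\pi$ be the orthogonal projection to the sum of the cuspidal $\pi'$ over $K$ with $\rho_{\pi'}=\rho_\pi|_{G_K}$. All of these have the same partial $L$-functions $L^S(s,\pi_K\times\chi)$.

\begin{proposition}\label{pullback}
There is a form $\Theta_K$ in two variables, independent of $\chi$, such that
$$e\,e_\pi D_\chi=\Big[L^S(s,\pi_K\times\chi)\prod_{v\mid p}\prod_{i=1}^n\gamma\big(s,(\theta_i\circ N_{K_v/\Q_p})\chi_v,\bar\psi_v\big)^{-1}\Big]_{s=1-r}\cdot\Theta_K .$$
The bracket is regular at $1-r$ if $\Theta_K\neq0$.
\end{proposition}
\begin{proof}
Embed $\Sp_{2n}\times\Sp_{2n}$ in $\Sp_{4n}$ in the standard way. The open orbit is represented by $\delta=wn(\mat0110)$. Its stabilizer consists of the pairs $(g^\natural,g)$, where $\natural$ is conjugation by $\mat0110$. By the basic identity \cite[Thm.~3.6]{PSS}, the $\pi'$-component of the pullback, with the second variable twisted by $\natural$, is the kernel of the operator $\bigotimes_vZ_v$, where
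$$Z_v=\int_{\Sp_{2n}(K_v)}f_v(\delta(g,1))\,\pi'_v(g^{-1})\,dg .$$

\emph{Places outside $S$.} At finite places the normalized operator is $L(s,\pi'_v\times\chi_v)e_{\Sp_{2n}(\oo_v)}$ by \cite[Prop.~4.1]{PSS}. At a real place it is a scalar on the minimal $K$-type, independent of $\chi$. At $s=1-r$ this scalar is a non-zero multiple of $\prod_j\Gamma(1-r+k_j-j)$, by the theorem and the corollary in the introduction of \cite{Liu2}. So it is finite and non-zero.

\emph{Places in $S$.} For $g=\bar n(y)m(b^{-1})n(x)$, a matrix multiplication gives
\begin{equation}\label{bigcell}
f(\delta(g,1))=\chi(\det b)|\det b|^{s+n}f\big(wn(\mat xb{{}^tb}{-y})\big),
\end{equation}
and $dg$ is a constant times $|\det b|^{-n-1}dy\,d^\times b\,dx$. For $\ell\ne p$ it follows that
\begin{equation}\label{tame}
Z_\ell=c_\ell\vol(\Gamma(\mathfrak a))\,e_{\Gamma(\mathfrak a)},
\end{equation}
where $c_\ell$ is independent of $\chi$. If $K=\Q$ and $\ell\in\Sigma$, it is a power of $\ell$.

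At $p$, let $\phi$ be the Schwartz function on $M_n(K_p)$ whose Fourier transform, for the kernel $\bar\psi(\tr b\,{}^tR)$, is $\chi_p(\det R)1_\CC(R)$. Put $N_0=n(p^{-h}\dd^{-1}\Sym_n(\oo_p))$ and $\bar N_0=\bar n(\dd^{-1}\Sym_n(\oo_p))$. For $\operatorname{Re}s$ large, \eqref{bigcell} gives
$$Z_p=c_p\int_{\GL_n(K_p)}\phi(b)\chi(\det b)|\det b|^{s-1}\,e_{N_0}\pi'_p(m(b))e_{\bar N_0}\,d^\times b .$$
We may assume that $e\pi'_p\ne0$. By Sect.~\ref{s:galois}, $\pi'_p$ is a subquotient of the principal series of the regular character $\theta\circ N$. Let $j:\pi'_p\to\sigma$ be the projection to the summand, with cuspidal support $\{\theta_i\circ N\}$, of the normalized Jacquet module for the Siegel parabolic. By the geometric lemma, $\sigma$ is a subquotient of the principal series of $\GL_n(K_p)$ with these characters. For a $\BB$-fixed vector $v$, the vector $ev$ depends only on $j(v)$.

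We may move $j$ inside the integral. Indeed, $\phi\cdot\chi\circ\det$ is left invariant under a congruence subgroup $M_0$. For fixed $v$ and $b$ in the bounded support of $\phi$, the vector $\pi'_p(m(b))v$ is fixed by an open subgroup of $\bar n(\Sym_n(K_p))$ that does not depend on $b$. So the vectors $e_{N_0}e_{M_0}\pi'_p(m(b))v$ stay in a finite-dimensional space.

Since $j\circ\pi'_p(m(b))=|\det b|^{(n+1)/2}\sigma(b)\circ j$, we obtain the Godement--Jacquet integral of $\sigma\otimes\chi_p$ at $s$. Its functional equation \cite[\S3]{GJ} gives
$$j\circ Z_p=c_p\,\gamma(s,\sigma\otimes\chi_p,\bar\psi)^{-1}\Big(\int_\CC\sigma({}^tR^{-1})\,d^\times R\Big)\circ j\circ e_{\bar N_0}.$$
The $\gamma$-factor is the product in the statement. Therefore $eZ_p=\gamma^{-1}\Theta_p$, where
\begin{equation}\label{thetap}
\Theta_p=c_p\vol(\CC)\;e\circ e_\BB\circ e_{\BB^\natural}
\end{equation}
does not depend on $\chi$ or $s$. Sum over $\pi'$ and continue to $s=1-r$.
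\end{proof}

\section{An equivariant presentation of the deformation ring}
Consider the deformations of $\bar\rho_\pi|_{G_F}$ to $\SO_{2n+1}$ that are unramified outside $S$ and preserve, at each $v\mid p$, a self-dual flag lifting the residual one. The flag is unique, because the residual graded characters are distinct. The functor is represented by a complete Noetherian local $\OO$-algebra $\RR^\sharp$, which is topologically generated by traces. The group $G$ acts on $\RR^\sharp$ by conjugation.

The universal flags give $G$-equivariant characters $\delta_i:F_p^\times\to(\RR^\sharp)^\times$, $1\le i\le n$. Define
$$\RR=\RR^\sharp\big/\big(\delta_i(gu_0)-\epsilon(gu_0)^{k_i-i}:\ g\in G,\ 1\le i\le n\big).$$
The representation $\rho_\pi$ defines a $G$-invariant point $\lambda:\RR\to\OO$. Let $\RR_H$ be the quotient of $\RR$ by the ideal generated by all $gx-x$, $g\in H$.

\begin{proposition}\label{presentation}
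There are a finite free $G$-set $I$ and an equivariant isomorphism
$$\RR\cong\OO[[Y_i:i\in I]]/(f_i:i\in I),\qquad gY_i=Y_{gi},\quad gf_i=f_{gi},\quad\lambda(Y_i)=0 .$$
\end{proposition}
\begin{proof}
Let $D$ be an Artinian local $\OO$-algebra with residue field $\OO/p$ and an action of $G$. We first describe the equivariant maps $\RR^\sharp\to D$. Let $\rho$ be the corresponding representation of $G_F$. By Schur's lemma there is, for each $\gamma\in G_{\Q,S}$, a unique lift $\rho(\gamma)\in\SO_{2n+1}(D)$ of $\bar\rho_\pi(\gamma)$ with
$$\rho(\gamma x\gamma^{-1})=\rho(\gamma)\,\gamma(\rho(x))\,\rho(\gamma)^{-1}\qquad(x\in G_F).$$
Uniqueness shows that $\rho$ is a $1$-cocycle on $G_{\Q,S}$. The flag at a place above $p$ is unique, so it is stable under the resulting semilinear action of $G_{\Q_p}$. Conversely, such a cocycle with a stable flag gives an equivariant map.

So equivariant maps form a deformation problem over $\Q$. Along a small extension whose kernel has trivial $G$-action, it is governed in the usual way by the complex
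$$C^\bullet=\operatorname{Cone}\big(C^\bullet(G_{\Q,S},\bar{\mathfrak g})\to C^\bullet(G_{\Q_p},\bar{\mathfrak g}/\bar{\mathfrak b})\big)[-1].$$
That is, the obstruction to lifting lies in $H^2(C^\bullet)$, and the lifts form a torsor under $H^1(C^\bullet)$.

We have $H^0(C^\bullet)=0$. Since $S$ contains a prime other than $p$, Poitou--Tate duality shows that $H^2(G_{\Q,S},\bar{\mathfrak g})\to H^2(G_{\Q_p},\bar{\mathfrak g})$ is onto, so $H^3(C^\bullet)=0$. Complex conjugation has a $(-1)$-eigenspace of dimension $n^2+n$ on $\bar{\mathfrak g}$, and $\dim\bar{\mathfrak g}/\bar{\mathfrak b}=n^2$. The Euler characteristic formulas give
$$\dim H^2(C^\bullet)=d-n,\qquad\text{where }d=\dim H^1(C^\bullet).$$

The $G$-coinvariants of the cotangent space of $\RR^\sharp/p$ are dual to $H^1(C^\bullet)$. The group algebra $(\OO/p)[G]$ is local. By Nakayama's lemma there is an equivariant surjection $\mathcal S\to\RR^\sharp$, where $\mathcal S$ is a power series ring on $d$ free orbits of variables, that is an isomorphism on these coinvariants. Let $\mathfrak i$ be its kernel and $\mathfrak m$ the maximal ideal of $\mathcal S$.

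An invariant functional $\alpha:\mathfrak i/\mathfrak{mi}\to\OO/p$ defines, by pushout, an equivariant small extension $\mathcal S_\alpha\to\RR^\sharp$. After passing to a sufficiently deep Artinian quotient, it gives an obstruction class in $H^2(C^\bullet)$ that is linear in $\alpha$. Suppose the class vanishes, so that the extension has an equivariant section. The two resulting maps $\mathcal S\to\mathcal S_\alpha$ differ by an invariant functional on the cotangent space of $\mathcal S/p$. Every such functional factors through $\RR^\sharp$. So the two maps agree on $\mathfrak i$, and $\alpha=0$.

Hence $\dim(\mathfrak i/\mathfrak{mi})_G\le d-n$, and $\mathfrak i$ is generated by the orbits of $d-n$ elements. Passing to $\RR$ adds $n$ more orbits. Finally, translate the variables so that $\lambda(Y_i)=0$.
\end{proof}

Since $\lambda(f_i)=0$, we can write $f_i=\sum_ja_{ij}Y_j$. Doing so for one $i$ in each orbit, we arrange that $a_{gi,gj}=ga_{ij}$. Define
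$$t_H=\det a^H\in\RR_H .$$
In $\RR_H$ the matrix $a^H$ kills the vector $(Y_j)_{j\in H\backslash I}$. By Cramer's rule,
\begin{equation}\label{kill}
t_H\cdot\ker(\lambda:\RR_H\to\OO)=0 .
\end{equation}

\begin{lemma}\label{length}
Put $\iota=[\Z_p^\times:J_\Q]^n\prod_{q\in\Sigma}(q-1)^n$. Then $\val\eta\le\val\lambda(t_G)\le\val(\iota\eta)$.
\end{lemma}
\begin{proof}
The matrix $\lambda(a^G)$ presents the cotangent module of $\RR_G$ at $\lambda$. So $\val\lambda(t_G)$ is the length of its dual $\Sel'$. The norm of $u_0$ generates the principal units of $J_\Q$. By the description of equivariant maps above, $\Sel'$ is therefore defined like $\Sel$, with two changes: ramification is allowed at $\Sigma$, and the class with values in $\mathfrak t\otimes E/\OO$ need only vanish on $J_\Q$. Thus there is an exact sequence
$$0\to\Sel\to\Sel'\to\Hom(\Z_p^\times/J_\Q,E/\OO)^n\oplus\bigoplus_{q\in\Sigma}H^0(\Q_q,\mathfrak g(-1)\otimes E/\OO).$$
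The summand at $q$ has length $\val\det(\Frob_q-q\mid\mathfrak g)$. By the hypothesis on $\Sigma$, the operator $\Frob_q$ on $\mathfrak g$ has the eigenvalue $1$ with multiplicity $n$, and no other eigenvalue congruent to $1$. So this length is $n\val(q-1)$.
\end{proof}

\section{The global congruences}
\subsection{Coherence of the Eisenstein series}
Fix $T'\in\Sym_n(\Q)$ and take the $T'$-th Fourier coefficient in the second variable, so that $D_\chi$ becomes a form in one variable.

A \emph{$\Lambda$-adic form over $F_H$} is a collection of modular forms $(f_\chi)_\chi$ whose coefficients $a(T,L;f_\chi)$ are the specializations of elements $a_H(T,L)\in\Lambda[H^\ab]$. Suppose we have one for each $H$, compatibly with the action of $G$. We call this family \emph{coherent} if the following holds: for all $A\trianglelefteq C\le G$ and all $(T,L)$ over $F_C$, the system $(\ver_Ha_H(T,L))_{A\le H\le C}$ is coherent.

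Since $\Lambda[H^\ab]$ is compact, a sequence in it converges as soon as all its finite order specializations do. Hence a limit of coherent families, taken coefficientwise for each $\chi$, is a coherent family.

\begin{proposition}\label{eiscoh}
The forms $eD_\chi$ make up a coherent family of $\Lambda$-adic forms.
\end{proposition}
\begin{proof}
It suffices to treat $U^jD_\chi$ for $j\ge1$. Indeed, these forms then have bounded coefficients, so $U^{j!}D_\chi\to eD_\chi$.

Fix $A\trianglelefteq C$ and use Lemma \ref{Up}. The matrices $R$ occurring over $F_H$ are the $H$-fixed ones among those occurring over $F_A$. At $p$ this follows from the uniqueness of the decomposition $N^-\cdot\diag\cdot N^+$, and elsewhere it is clear. By Lemma \ref{coh} we may fix $\beta$, replace $C$ by its stabilizer, and treat the factors one at a time.

Let $\boldsymbol\chi_H:\A_{F_H}^\times\to\Lambda[H^\ab]^\times$ be the character whose specializations are the $\chi$, and put $\Xi_H=\boldsymbol\chi_H\epsilon^r$. The transfer corresponds to the inclusion of id\`ele groups. By our choice of $\varphi$,
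\begin{equation}\label{xi}
\ver_H\circ\,\Xi_H=\Xi_A|_{\A_{F_H}^\times}.
\end{equation}

\emph{Elementary factors.} Let $x$ be an id\`ele of $F_C$. The values over $F_H$ of $\epsilon(x)$, $|\det y|$, $\bar\psi_\ell(\tr R)$ and the norm of $(t^j)^{\kk-k}\PP(\beta)$ are the $[C:H]$-th powers of their values over $F_C$, and lie in $\OO$. They are coherent by Lemma \ref{norm}. By \eqref{xi}, so is $\boldsymbol\chi_H(x)=\Xi_H(x)\epsilon(x)^{-r}$.

\emph{Siegel series.} Multiply out $\prod_vF_v$ using \eqref{siegel}. A term is indexed by an overlattice $M'$, together with a set of primes for each possible binomial factor of $G_v$, namely the primes at which its non-constant term is chosen. The term is a sign times a product of powers of $\boldsymbol\chi_H(\mathfrak c)$ and $N\mathfrak c$, for certain ideals $\mathfrak c$ prime to $S$.

The invariants $d,\xi,\xi'$ do not change in an unramified extension of odd degree. So the indices over $F_H$ are the $H$-fixed indices over $F_A$. The sign does not change, since there is an odd number of primes above each prime. By the previous paragraph each term is coherent for its stabilizer, and Lemma \ref{coh} applies.

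\emph{The Hecke $L$-value.} Add to $S$ the primes of $F_C$ at which $\chi_\beta$ ramifies, which does not change the $L$-values. Let $\zeta_H$ be the Deligne--Ribet pseudomeasure of $F_H$ for this set \cite{DR}. The character $\Xi_H\chi_\beta$ is totally even, and $l_H=(\Xi_H\chi_\beta)(\zeta_H)$ interpolates $L^S(1-r,\chi\chi_\beta)$.

We have $l_H\in\Lambda[H^\ab]$. To see this, let $g_0$ be the id\`ele equal to a generator of $\mu_{p-1}$ above $p$ and to $1$ elsewhere. Then $(1-g_0)\zeta_H$ is a measure. The character $\chi_\beta$ is trivial above $p$, and $p-1\nmid r$, so $1-\Xi_H\chi_\beta(g_0)\in\Z_p^\times$.

Let $H''$ be the normalizer of $H$ in $C$. The main theorem of Ritter--Weiss \cite{RW2} provides an id\`ele class $g$ of $F_{H''}$, non-trivial on the cyclotomic $\Z_p$-extension, such that
$$(1-g)\sum_{H\le H'\le H''}\mu(H,H')\,2^{-[F_{H'}:\Q]}\ver(\zeta_{H'})$$
is a trace for $H''/H$ in the Iwasawa algebra of the totally real ray class group of $F_H$. Apply $\ver_H\circ\,\Xi_H\chi_\beta$ and use \eqref{xi}. We find that $1-\Xi_A\chi_\beta(g)$ kills the class of $\sum\mu(H,H')2^{-[F_{H'}:\Q]}\ver_{H'}l_{H'}$ in $\widehat H^0(H''/H,\Lambda[A^\ab]^H)$.

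As $\Lambda[A^\ab]^H$ is a permutation module, this group is a sum of modules $\Lambda/p^i$. The element $1-\Xi_A\chi_\beta(g)$ divides $1-\tilde\gamma$ for some $\gamma\ne1$, so it is not a zero divisor on them. Hence the class is zero. By Lemmas \ref{coh} and \ref{norm}, $(\ver_Hl_H)$ is coherent.
\end{proof}

\subsection{The projection}
Let $P=\OO[X_\mathfrak P]$, where $\mathfrak P$ runs over the primes of $F$ above the primes $\ell\notin S$ that split completely in $F$. The group $G$ permutes the variables freely. The ring $P_H$ acts on modular forms over $F_H$: the variable $X_\mathfrak P$ acts by the Hecke operator at $\mathfrak P\cap F_H$ whose Satake transform is the trace of the standard representation. There is also an equivariant map $P\to\RR$ sending $X_\mathfrak P$ to the trace of $\Frob_\mathfrak P$. It has dense image by Chebotarev's theorem.

\begin{lemma}\label{hecke}
If $(f_H)$ is a coherent family of $\Lambda$-adic forms and $b$ is an equivariant matrix over $P$, then $(\det b^H\cdot f_H)$ is a coherent family.
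\end{lemma}
\begin{proof}
Choose coset representatives in the Siegel parabolic. A power of one of our Hecke operators then acts by
$$a(T,L)\mapsto\sum_{L'}c(T,L,L')\,a(T,L'),$$
a finite sum in which $c$ depends only on the local data over $\Q_\ell$. The number $c$ is a $\Z[1/\ell]$-linear combination of values of $\psi_\ell$. Scaling the argument of $\psi_\ell$ by $\Z_\ell^\times$ does not change it, since $\GSp_{2n}(\Z_\ell)$ normalizes each double coset. So $c\in\Z[1/\ell]$.

Fix $A\trianglelefteq C$ and $(T,L)$ over $F_C$. The matrix $b^A$ over $P_A$ is equivariant for $C/A$. Hence $\ver_H$ of the coefficient of $\det b^H\cdot f_H$ at $(T,L)$ is a sum over the $H$-fixed pairs $(\mathbf m,L')$, where $\mathbf m$ is a monomial of $P_A$ and $L'$ is a lattice over $F_A$. Let $C'$ be the stabilizer of such a pair. Its term is the product of three factors:
\begin{itemize}
\item the coefficient of $\mathbf m$ in $\ver_H\det b^H$, which is coherent for $C'/A$ by Lemma \ref{det};
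\item the product of the local numbers $c$ over the primes of $F_H$, which is the $[C':H]$-th power of the same product over $F_{C'}$;
\item the element $\ver_Ha_H(T,L')$.
\end{itemize}
Now apply Lemmas \ref{norm} and \ref{coh}.
\end{proof}

\begin{proposition}\label{projcoh}
The forms $\lambda(t_H)\,e\,e_\pi D_\chi$ make up a coherent family of $\Lambda$-adic forms.
\end{proposition}
\begin{proof}
The forms $eD_\chi$ over $F_H$ lie in a finite-dimensional space $M_H$ of ordinary forms. Each system of eigenvalues in $M_H$ has a Galois representation, so it defines a homomorphism $P\to\overline\Z_p$. Call the system \emph{congruent} if this homomorphism is congruent to $\lambda$.

Choose $b\in P$ with $\lambda(b)=1$ that vanishes residually at the finitely many non-congruent systems, for all $H$. A product of elements $1-(X_\mathfrak P-\lambda(X_\mathfrak P))^c$ will do. Apply Lemma \ref{hecke} to the diagonal matrices $(gb^{j!})_{g\in G}$ and let $j\to\infty$. By Proposition \ref{eiscoh}, the projections of the $eD_\chi$ to the congruent part of $M_H$ form a coherent family.

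Let $\rho'$ belong to a congruent system. Its restriction to $G_F$ has reduction $\bar\rho_\pi|_{G_F}$, by Chebotarev's theorem and because $p>2n+1$. So $\rho'$ is irreducible. Hence the congruent part of $M_H$ is cuspidal, and $P_H$ acts on it semisimply. The flags of $\rho'$ lift the residual flags, since $J_{F_H}$ contains the roots of unity of order prime to $p$. As the norms of the $gu_0$ lie in $J_{F_H}$, \eqref{ord} shows that $\rho'|_{G_F}$ is a point of $\RR_H$.

By \eqref{kill}, $t_H$ vanishes at this point unless it is $\lambda$. In that case $\rho'$ is the twist of $\rho_\pi|_{G_{F_H}}$ by a character of $H$, and taking determinants shows that the character is trivial. So $t_H$ acts on the congruent part as $\lambda(t_H)e_\pi$. Finally, approximate $(a_{ij})$ by equivariant matrices over $P$, apply Lemma \ref{hecke}, and pass to the limit.
\end{proof}

\subsection{The period}\label{s:period}
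Let $\Theta$ be the form of Proposition \ref{pullback} for $F=\Q$, $\Sigma=\emptyset$ and $J=\Z_p^\times$. In this case $\lambda(t_G)$ is $\eta$ times a unit, by Lemma \ref{length}. By Proposition \ref{projcoh}, each Fourier coefficient of $\eta\Theta$, multiplied by the bracket in \eqref{Lstar} at $\tau=\nu$, is interpolated in $\nu$ by an element of $\Lambda$.

If all these elements vanish, we agree that (c) fails. Otherwise the non-zero coefficients of $\eta\Theta$ have ratios in $E$ and valuations bounded below. We define
$$\Omega^{-1}=\text{a Fourier coefficient of $\eta\Theta$ of least valuation.}$$
The corresponding element of $\Lambda$ is $\LL_\pi$. Thus (c) says that the $\Lambda$-adic form $\eta\,e\,e_\pi D$ over $\Q$ is non-zero modulo $p$. We now return to general $F$, $\Sigma$ and $J$.

\begin{lemma}\label{base}
Some Fourier coefficient $c$ of $\lambda(t_G)\,\Omega\,\Theta_\Q$ has $\val c\le0$.
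\end{lemma}
\begin{proof}
We compare $\Theta_\Q$ with $\Theta$ place by place. At $p$ the exponent $\theta$ is unramified. So in \eqref{thetap} only $\vol(\CC)$ changes, and it is divided by $[\Z_p^\times:J_\Q]^n$. At $q\in\Sigma$, by \eqref{tame}, the projector $e_q=e_{\Sp_{2n}(\Z_q)}$ is replaced by a $p$-adic unit times $|\Sp_{2n}(\mathbb F_q)|^{-1}e_{\Gamma(q)}$. As $p>2n$, this group order has valuation $n\val(q-1)$. Therefore
$$\Theta=(\text{unit})\cdot\iota\cdot\Big(\prod_{q\in\Sigma}e_q\Big)\Theta_\Q .$$

On the representations $\pi'$ that occur, $e_q$ acts as a $\Z_{(p)}$-linear combination of elements of $\Sp_{2n}(\Z_q)$. Indeed, by (LG) their exponents at $q$ are unramified. So averaging over the pro-$q$ Iwahori subgroup already gives vectors fixed by the Iwahori subgroup. The index of the latter is $\equiv2^nn!\not\equiv0\pmod p$.

By the $q$-expansion principle, that is, the irreducibility of the Igusa tower \cite[V.7]{FC}, elements of $\Sp_{2n}(\Z_q)$ preserve the least valuation of the Fourier coefficients. Hence $\iota\eta\,\Omega\,\Theta_\Q$ has a coefficient of valuation at most $0$. Now use Lemma \ref{length}.
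\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Let $(T,T')$ be the index of the coefficient in Lemma \ref{base}. Let $v_H\in\Lambda[H^\ab]$ be the coefficient at $(T,T')$ of the family in Proposition \ref{projcoh}. Then $(v_H)$ is coherent.

Partial $L$-functions are invariant under induction. The $\gamma$-factors are invariant up to Langlands' constants, which depend only on the field. So Proposition \ref{pullback} gives constants $c_H\in\overline\Q_p$ with
\begin{equation}\label{interp}
\nu\chi(v_H)=c_H\,L^*_S\big((\Ind_H^G\chi)\otimes\nu\big)
\end{equation}
for all characters $\chi$ of $H^\ab$ and all finite order $\nu$. Here $\val c_G\le0$.

The augmentation of $v_G$ is $c_G\LL_\pi$ times the inverse Euler factors at $\Sigma$. Each of these is a polynomial over $\OO$, with constant term $1$, in a non-trivial element of $\Gamma$. So it is non-zero modulo $p$. By (c), and since $v_G$ is integral, $c_G\in\OO^\times$ and the augmentation of $v_G$ is non-zero modulo $p$.

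If $A$ has index $p$ in $C$, then $v_A-\ver_Cv_C$ is a trace for $C/A$, so its augmentation is divisible by $p$. By descending induction, every $v_H$ has augmentation non-zero modulo $p$. Thus $v_H\in\hL[H^\ab]^\times$ and $c_H\ne0$.

Every irreducible representation of $G$ is monomial. By \eqref{interp}, for each representation $\tau$ the values $L^*_S(\tau\otimes\nu)$ are interpolated by a non-zero element $l(\tau)\in\Lambda\otimes\overline\Q_p$. This element is unique, so $l$ is multiplicative in $\tau$. Proposition \ref{K1} gives $u\in\hL[G]^\times$ with $\det\tau(u)=l(\tau)$. In particular $l(\tau)\in\Lambda\otimes\overline\Z_p$.

It remains to descend from $\hL$ to $\Lambda_{(p)}$. Since $p$ is odd, $E[G]$ is a product of matrix algebras over fields, by Roquette's theorem. The reduced norm of $u$ lies in the center of $\Lambda[1/p][G]$. In a matrix algebra over a field, the matrices of a given non-zero determinant are dense among those over the completion. So $u$ is a limit of elements of $\operatorname{Frac}(\Lambda)[G]$ with the same reduced norm. As $\hL[G]^\times$ is open, one of them lies in $\hL[G]^\times\cap\operatorname{Frac}(\Lambda)[G]=\Lambda_{(p)}[G]^\times$. This is $\LL$.

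If $L^*_S(1)$ is a unit, the same induction shows that every $v_H$ is a unit of $\Lambda[H^\ab]$. We then apply Proposition \ref{K1} with $B=\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For 1, choose $F$ such that $\tau$ and $\tau'$ factor through $G$. Then $\det\tau(\LL)-\det\tau'(\LL)$ is divisible by $a$ in $\Lambda_{(p)}\otimes\overline\Z_p$, hence in $\Lambda\otimes\overline\Z_p$. Evaluate at $\nu=1$.

For 2, the units of $\OO[G]$ with the required determinants form a non-empty compact set for each finite quotient $G$ of $\mathcal G$. Their inverse limit is non-empty.
\end{proof}

\appendix
\section{The $\mu$-invariant over $\Q$}\label{app}
\begin{proposition}
Suppose that $k_1>\dots>k_n$, that $1<r<k_n-n$, and that $L^N(1-r,\pi\times\chi_0)\ne0$. Then $\LL_\pi\in\Lambda^\times$ for all but finitely many of the primes $p$ that satisfy {\rm(a), (b)} and $\Sel=0$.
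\end{proposition}
\begin{proof}
Let $\Psi$ be obtained from $\Theta$ by replacing the factor $\Theta_p$ by the spherical projector $e_p$. It has level $N$ and is independent of $p$. Let
$$c(\theta)=\prod_{\alpha>0}\frac{1-p^{-1}\theta(\alpha^\vee(p))^{-1}}{1-\theta(\alpha^\vee(p))^{-1}}$$
be Macdonald's $c$-function. Our assumptions give $\val\theta(\alpha^\vee(p))^{-1}\ge2$, so $c(\theta)\equiv1$. We claim that
\begin{equation}\label{psi}
\Theta=c(\theta)^{-1}(e\otimes e)\Psi .
\end{equation}
By \eqref{thetap}, $\Theta_p$ has rank one and is ordinary in both variables. So it is proportional to $(e\otimes e)e_p$, and we compare the two on a spherical vector $v_0$ of norm $1$. The constant $c_p\vol(\CC)$ is the volume $V$ of the big cell of $\Sp_{2n}(\Z_p)$, so $\Theta_pv_0=V\,ev_0$. The other operator gives $\langle ev_0,v_0\rangle\,ev_0$, and $\langle ev_0,v_0\rangle=Vc(\theta)$ by Macdonald's formula \cite[Thm.~4.2]{Cas}. This proves \eqref{psi}.

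Put $L=L^N(1-r,\pi\times\chi_0)$. The bracket in \eqref{Lstar}, for $\tau=1$ and $\Sigma=\emptyset$, is $L$ times
$$(1-\chi_0(p)p^{r-1})\prod_{i=1}^n\big(1-\chi_0(p)^{-1}\theta_i(p)^{-1}p^{-r}\big)\big(1-\chi_0(p)\theta_i(p)^{-1}p^{r-1}\big)\equiv1 .$$
Fix one prime satisfying (a) and (b). The form $D_{\chi_0}$ has algebraic Fourier coefficients. This property is preserved by $\Sp_{2n}(\A_f)$, and hence by $e$ and $e_\pi$. Applying $e_p$ in both variables to \eqref{psi}, we see that the non-zero form $L\Psi$ has algebraic coefficients. These have bounded denominators. So for all but finitely many $p$, all coordinates of $L\Psi$ and of its translates under $\Sp_{2n}(\Z/N)^2$ are $p$-integral, and the highest weight coordinate has a unit coefficient.

It remains to show that $ef\equiv f$ in the highest weight coordinate, for an integral form $f$ of level $N$ with the Hecke eigenvalues of $\pi$. Applied in each variable, this shows that $L\Theta$ is integral with a unit coefficient. Then $L/\Omega$ is a unit, and so is $\LL_\pi$.

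The argument is due to Hida. Let $T_j$ be the spherical Hecke operator of $m(t^j)$, normalized like $U^j$. Write $t^j=\diag(p^{a_i})$. Group the cosets $n(x)m(g)$ of $T_j$ according to $g$, with elementary divisors $p^{b_1},\dots,p^{b_n}$, $b_1\ge\dots\ge b_n$. The sum over $x$ contributes an algebraic integer of valuation at least $(n+1)\sum b_i$, and $m(g)$ lowers valuations by at most $\sum b_ik_i$. So the contribution of $g$ has valuation at least
$$\sum_i(a_i-b_i)(k_i-n-1).$$
The vector $b$ lies in the convex hull of the Weyl orbit of $a$, and $\kk-n-1$ is strictly dominant. So this is positive unless $b=a$. If $b=a$, take $g$ upper triangular. In the highest weight coordinate only its diagonal matters, and the valuation is positive unless the diagonal is $t^j$. The remaining cosets are those of $U^j$, so $U^jf\equiv T_jf$. By Macdonald's formula the eigenvalue of $T_{j!}$ tends to $c(\theta)\equiv1$. Hence $ef\equiv f$.
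\end{proof}

\end{document}
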